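\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}

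\title[Local rigidity of real hyperbolic lattices]
{Local rigidity without infinitesimal rigidity for real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40; Secondary 11F27, 11F46, 11F75}
\keywords{Hyperbolic lattices, local rigidity, bending, cup products, theta lifts, Hilbert--Siegel modular forms}

\begin{document}
\begin{abstract}
For every sufficiently large odd $n$, we exhibit a cocompact arithmetic lattice in $\SO_0(n,1)$ that is locally rigid in $\SO(N,1)$ for all $N>n$, although its infinitesimal deformations in $\SO(n+1,1)$ form a space of dimension at least $cn^2$.
We identify the second order obstruction with the dual of the restriction of Hilbert--Siegel cusp forms to the diagonal.
We then prove that this restriction is surjective in large weight.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

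\section{Introduction}

A cocompact lattice $\Gamma\subset\SO_0(n,1)$, $n\ge3$, cannot be deformed inside $\SO(n,1)$, but it may deform inside $\SO(n+1,1)$.
Such deformations correspond to flat conformal structures on the quotient of hyperbolic space by $\Gamma$, and to first order they are classified by $H^1(\Gamma,\R^{n,1})$.
If this group vanishes, then $\Gamma$ is locally rigid by Weil's criterion \cite{Wei64}.
In this paper, we ask whether a lattice of large dimension can be locally rigid in $\SO(n+1,1)$, and whether this can happen when $H^1(\Gamma,\R^{n,1})\ne0$.
We show that both answers are positive.

The main source of deformations is bending along an embedded totally geodesic hypersurface, studied by Johnson and Millson \cite{JM87}.
A hypersurface that is only immersed still defines a class in $H^1(\Gamma,\R^{n,1})$.
For congruence lattices defined by quadratic forms, Funke and Millson \cite{FM06} showed that these classes are Fourier coefficients of a modular form, and Bergeron, Millson, and Moeglin \cite{BMM17} proved that they span.
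Much less is known about which classes integrate; see \cite[\S11]{Kap08} for a survey.
Johnson and Millson found obstructed sums of bending classes, but their lattices still deform along each summand.

For $n=3$, many locally rigid examples arise by Dehn filling \cite{Kap94,Sca02,FP08}, and for deformations in $\SL_4(\R)$ there are closed $3$-manifolds that are locally but not infinitesimally rigid \cite{CLT06}.
We know of no earlier cocompact lattice of large dimension that is locally rigid in $\SO(n+1,1)$.
For complex hyperbolic lattices, second order rigidity theorems were proved by Goldman--Millson \cite{GM87} and Kim--Klingler--Pansu \cite{KKP}.
They detect the obstruction with the K\"ahler form, which has no counterpart in the real case.

\subsection{Main results}
Let $F$ be a totally real field of degree $d\ge2$ and narrow class number one, with ring of integers $\OO$.
Let $(V,Q)$ be a quadratic space over $F$ of dimension $m=n+1$, of signature $(n,1)$ at one real place $v_1$ and positive definite at the others.
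Let $\fn\subset\OO$ be a squarefree ideal prime to $2$.

We call an $\OO$-lattice $L\subset V$ with $Q(L)\subset\OO$ \emph{balanced of level $\fn$} if $L_\fp$ is unimodular for $\fp\nmid\fn$, and if for $\fp\mid\fn$ one has
$$
L_\fp\simeq M_0\perp M_1(\varpi),\qquad M_0,\ M_1\text{ unimodular of rank at least }m/4.
$$
Here $\varpi$ is a uniformizer, $M(a)$ denotes $M$ with its form multiplied by $a$, and unimodularity refers to $Q(x+y)-Q(x)-Q(y)$.
The condition at $2$ forces $n$ to be odd.
The stabilizer of $L$ in $\Spin(V)(F)$ maps onto a cocompact lattice $\Gamma_L\subset\SO_0(n,1)$.

\begin{theorem}\label{thm:cup}
Fix $F$ and $\fn$.
There exist $n_0$ and $c>0$ such that the following holds for every balanced lattice $L$ of level $\fn$ with $n\ge n_0$.
\begin{enumerate}[(i)]
\item One has $\dim H^1(\Gamma_L,\R^{n,1})\ge c\,n^d$.
\item The cup product $\Sym^2H^1(\Gamma_L,\R^{n,1})\to H^2(\Gamma_L,\Lambda^2\R^{n,1})$ is injective.
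\end{enumerate}
\end{theorem}

A homomorphism into a Lie group is \emph{locally rigid} if all nearby homomorphisms are conjugate to it.
In Subsection \ref{subsec:examples} we write down balanced lattices of one fixed level over $\Q(\sqrt5)$ in every large even rank.
This gives the following consequence.

\begin{theorem}\label{thm:rigid}
The lattices $\Gamma_L$ of Theorem \ref{thm:cup} are locally rigid in $\SO(n+r,1)$ and in $\SO(n,1+r)$ for every $r\ge1$, and also in $\SL_{n+1}(\R)$.
The scheme $\operatorname{Hom}(\Gamma_L,\SO(n+1,1))$ is nonreduced at the inclusion.
In particular, for every sufficiently large odd $n$ there is a cocompact lattice in $\SO_0(n,1)$ that is locally rigid, but not infinitesimally rigid, in $\SO(n+1,1)$.
\end{theorem}

\begin{remark}
The groups $\Gamma_L$ have torsion.
We do not obtain torsion-free examples or examples with $n$ even, and we have not computed $n_0$.
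The rigidity does not pass to all subgroups of finite index, since suitable congruence subgroups can be bent.
We use the spanning theorem of \cite{BMM17}, whose proof relies on Arthur's endoscopic classification.
\end{remark}

The main step is a statement about modular forms.
Let $\kappa=(\kappa_v)_{v\mid\infty}$ be a weight with $\kappa_v\in\{k,k+1\}$, and let $\chi$ be a real character modulo $\fn$ with $\chi(-1)=(-1)^{\sum\kappa_v}$.
Write $S_g$ for the space of Hilbert--Siegel cusp forms of genus $g$, weight $\kappa$, level $\Gamma_0(\fn)$, and character $\chi$.

\begin{theorem}\label{thm:witt}
If $k$ is sufficiently large in terms of $F$ and $\fn$, then restriction to the diagonal is a surjection $S_2\to\Sym^2S_1$.
\end{theorem}

\subsection{Methods of proof}
We use the theta series of Kudla--Millson \cite{KM90}, with the coefficients introduced by Funke--Millson \cite{FM06}.
The product of two such series of genus one is the diagonal restriction of a series of genus two, a principle that Kudla \cite{Kud97} applied to intersections of special cycles.
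The cup product is therefore injective if the genus one series spans $H^1$, the lifts in genus one and two are injective, and the diagonal restriction is surjective.

For trivial coefficients, injectivity of the lift has been proved under various lattice hypotheses, for example in \cite{BF10,MZ} in genus one and in \cite{KZ} in genus two.
We follow Rallis \cite{Ral84}, Li \cite{Li92}, and Bruinier--Funke \cite{BF10} in using the inner product formula.
For a balanced lattice of large rank, the finite part of the formula is dominated by its leading term, so no local zeta integral needs to be evaluated.

Over $\Q$ and in level one, the surjectivity of the diagonal restriction goes back to Igusa \cite{Igu62}.
To prove Theorem \ref{thm:witt}, we extend a form from the diagonal by a Poincar\'e series and show that the composite with restriction is a positive operator.
In large weight one expects a Poincar\'e series to be dominated by its identity term, as in \cite{KST11}.
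Here the unipotent terms are not negligible, because translates of the diagonal approach each other in the cusps.
We compute these terms exactly.
They multiply Fourier coefficients by values of Bessel functions, and each value is either nonnegative or exponentially small in $k$.

\subsection{Application to closed manifolds}
If $\Gamma$ is torsion-free, the classes in $H^1(\Gamma,\R^{n,1})$ are the holonomies of flat spacetimes over the closed hyperbolic manifold with group $\Gamma$ \cite{Bon05}.
Restriction to a subgroup of finite index is injective on real cohomology, so Theorem \ref{thm:cup} has the following consequence.

\begin{corollary}
Let $\Gamma$ have finite index in a lattice $\Gamma_L$ of Theorem \ref{thm:cup}.
Then $H^1(\Gamma,\R^{n,1})$ contains a subspace of dimension at least $c\,n^d$ in which no nonzero class is tangent to a deformation of $\Gamma$ in $\SO(n+1,1)$ or in $\SO(n,2)$.
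\end{corollary}

\noindent\textbf{Outline.}
Section \ref{sec:lattices} describes the totally geodesic hypersurfaces for $\Gamma_L$, and Section \ref{sec:weil} collects what we need about the Weil representation.
Section \ref{sec:theta} treats the theta lifts.
Theorem \ref{thm:witt} is proved in Section \ref{sec:restriction}.
In Section \ref{sec:rigidity} we deduce Theorems \ref{thm:cup} and \ref{thm:rigid} and give the examples.

\section{Balanced lattices and totally geodesic hypersurfaces}\label{sec:lattices}

\subsection{Hypersurfaces with coefficients}
Let $L$ be balanced of level $\fn$ and rank $m=2k\ge24$, and write $\Gamma=\Gamma_L$.
Since $d\ge2$, the space $V$ is anisotropic.
Fix a totally positive generator $\delta$ of the different of $F$, and put
$$
(x,y)=\delta^{-1}\bigl(Q(x+y)-Q(x)-Q(y)\bigr),\qquad
L^\#=\{x\in V:(x,L)\subset\delta^{-1}\OO\}.
$$
We identify $V\otimes_{v_1}\R$, with this bilinear form, with $E=\R^{n,1}$.
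Hyperbolic space $\mathbf H^n$ is one sheet of $\{z\in E:(z,z)=-1\}$.
We compute the cohomology of $\Gamma$ using $\Gamma$-invariant differential forms on $\mathbf H^n$.

The spinor norms of elements of $\SO(L)$ have even valuation outside $2\fn$, so they lie in a finite subgroup of $F^\times/F^{\times2}$.
Each nontrivial class in this subgroup is a nonsquare at some finite place.
Hence $\Gamma$ contains a principal congruence subgroup of $\SO(L)$.

Put $E_0=\R$ and $E_1=E$, and let $E_2$ be the traceless part of $\Sym^2E$.
For $x\in V$, let $x^{[j]}\in E_j$ be the projection of $x^j$, and let $\xi_x(z)=(x,z)$.
If $Q(x)$ is totally positive, define
\begin{equation}\label{eq:cj}
c_j(x)=\Bigl[\,\sum_{x'\in\Gamma x}x'^{[j]}\otimes\sqrt2\,e^{-2\pi\xi_{x'}^2}\,\dd\xi_{x'}\Bigr]\in H^1(\Gamma,E_j).
\end{equation}
The scalar form in each summand is a Thom form of the hyperplane $\xi_{x'}=0$.
Thus $c_j(x)$ is Poincar\'e dual to the immersed hypersurface defined by $x$, with coefficient $x^{[j]}$.

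\begin{theorem}[{\cite[\S1]{BMM17}}]\label{thm:BMM}
For $j=0,1,2$, the classes $c_j(x)$ with $Q(x)$ totally positive span $H^1(\Gamma,E_j)$.
\end{theorem}

In \cite{BMM17} this is proved for torsion-free congruence subgroups; see Theorem 1.5 there and the version with local coefficients that follows it.
The statement for $\Gamma$ follows by averaging over the quotient by a normal subgroup of this kind.

\subsection{Orbits of vectors}
For each prime $\fp$, the lattices $\varpi^iL_\fp$ and $\varpi^iL_\fp^\#$ with $i\in\mathbb Z$ are totally ordered by inclusion.
A \emph{chain lattice} is an $\OO$-lattice in $V$ all of whose completions belong to these chains.
For $0\ne x\in V$, let $M(x)$ be the smallest chain lattice containing $x$.

\begin{lemma}\label{lem:orbits}
Let $x,x'\in V$ with $Q(x)=Q(x')$ totally positive.
Then $x'\in\Gamma x$ if and only if $M(x)=M(x')$.
\end{lemma}

\begin{proof}
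The condition is necessary because $\Gamma$ preserves every chain lattice.
Assume that it holds, and fix $\fp$.
After multiplying $x$ and $x'$ by a power of $\varpi$, either both lie in $L_\fp\smallsetminus\varpi L_\fp^\#$, or $\fp\mid\fn$ and both lie in $L_\fp^\#\smallsetminus L_\fp$.
In the first case they are vectors of divisibility one in $(L_\fp,Q)$.
In the second case they are vectors of divisibility one in $(L_\fp^\#,\varpi Q)\simeq M_1\perp M_0(\varpi)$.
Each of these lattices has a unimodular summand of rank at least $6$, so it splits two hyperbolic planes.
By Eichler's criterion \cite[\S10]{Eic52}, a product of Eichler transvections of the lattice takes $x$ to $x'$.
Hence some $s_\fp\in\Spin(V)(F_\fp)$ stabilizes $L_\fp$ and takes $x$ to $x'$.

By Witt's theorem, an element of $\SO(V)(F)$ takes $x$ to $x'$.
The spaces $x^\perp$ and $V$ are indefinite at the same real places, so their special orthogonal groups have the same spinor norms \cite[101:8]{OM63}.
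We may therefore find $s\in\Spin(V)(F)$ with $sx=x'$, and we may take $s_\fp=s$ for almost all $\fp$.
Then $(s^{-1}s_\fp)_\fp\in\Spin(x^\perp)(\A_f)$.
By strong approximation for $\Spin(x^\perp)$, there is $s'\in\Spin(x^\perp)(F)$ such that $ss'$ stabilizes $L$.
\end{proof}

\begin{corollary}\label{cor:vanishing}
One has $H^1(\Gamma,\R)=H^1(\Gamma,E_2)=0$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:orbits} gives $-x\in\Gamma x$.
For even $j$, the terms of $x'$ and $-x'$ in \eqref{eq:cj} cancel.
Now apply Theorem \ref{thm:BMM}.
\end{proof}

\section{Modular forms and the Weil representation}\label{sec:weil}

\subsection{Hilbert--Siegel modular forms}\label{subsec:forms}
Let $g\in\{1,2\}$, let $G_g=\Symp_{2g}$ over $F$, and let $\HH_g$ be the product of $d$ Siegel upper half-spaces of genus $g$, with invariant measure $\dd\mu$.
For $\tau\in\HH_g$ put $Y=\operatorname{Im}\tau$.
We abbreviate $(\det Y)^\kappa=\prod_v(\det Y_v)^{\kappa_v}$ and $e(T\tau)=\exp(2\pi i\sum_v\operatorname{tr}T_v\tau_v)$.

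Let $\Delta_g$ be the group of $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in G_g(\OO)$ with $C\equiv0\pmod\fn$, and put $\chi(\gamma)=\chi(\det D)$.
Since $\fn$ is squarefree, $\chi$ is trivial on unipotent elements.
The space $S_g$ consists of the cusp forms with $f|_\kappa\gamma=\chi(\gamma)f$ for $\gamma\in\Delta_g$.
We write $|f|_\kappa=|f|(\det Y)^{\kappa/2}$, and $\lVert f\rVert$ for the Petersson norm.
The parity condition on $\chi$ implies that restriction to $\HH_1\times\HH_1\subset\HH_2$ maps $S_2$ into the space $\Sym^2S_1$ of symmetric tensors.

For $h=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Symp_{2g}(\R)$, set
$$
J(h)=\det\bigl(\tfrac12(A+D+i(C-B))\bigr).
$$
A unit lowest weight vector of scalar weight $a$ in a unitary representation has matrix coefficient $J^{-a}$.
If the singular values of $h$ are $e^{\pm t_1},\dots,e^{\pm t_g}$, then $|J(h)|=\prod_i\cosh t_i$.
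Thus $|J|$ is proper, it is at least $1$ with equality exactly on $\mathrm U(g)$, and
\begin{equation}\label{eq:J}
2^{-g}\lVert\Lambda^gh\rVert\le|J(h)|\le\lVert\Lambda^gh\rVert.
\end{equation}
The function $|J|^{-a}$ is integrable for $a>2g$.

\subsection{The inner product formula}
Let $\omega$ be the Weil representation of $G_g(\A)\times\mathrm O(V)(\A)$ on $\mathcal S(V(\A)^g)$ attached to $(\,,\,)$ and the standard additive character, where $\A$ denotes the adeles of $F$.
Let $K_g$ be the closure of $\Delta_g$ in $G_g(\A_f)$, and normalize the Haar measure so that $K_g$ has volume one.

Let $\varphi_g$ be the characteristic function of $\widehat L^g$.
The group $K_g$ acts on $\varphi_g$ by $\chi(\det D)$, where $\chi$ is the quadratic character modulo $\fn$ attached to the discriminant of $V$.
The signatures of $V$ give $\chi(-1)=(-1)^{dk-1}$.
Outside Section \ref{sec:restriction}, we always take this character and the weight
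$$
\kappa_{v_1}=k+1,\qquad\kappa_v=k\quad(v\ne v_1).
$$

\begin{lemma}\label{lem:finite}
If $m$ is sufficiently large in terms of $F$, then
$$
\int_{G_g(\A_f)\smallsetminus K_g}|\langle\omega(h)\varphi_g,\varphi_g\rangle|\,\dd h\le\tfrac12\lVert\varphi_g\rVert^2 .
$$
\end{lemma}

\begin{proof}
Fix $\fp$ of norm $q$.
For a unimodular $\OO_\fp$-lattice $M$ of rank $r$, the function $\mathbf 1_{M^g}$ is an eigenvector of $G_g(\OO_\fp)$, or of its metaplectic cover if $r$ is odd.
By the Cartan decomposition, its normalized matrix coefficient has absolute value $\lVert\Lambda^gh\rVert^{-r/2}$.
For $M(\varpi)$, the same formula holds with $h$ replaced by its conjugate $h'$ under $\operatorname{diag}(\varpi I_g,I_g)$.

Put $\nu_\fp(h)=\lVert\Lambda^gh\rVert$ if $\fp\nmid\fn$, and $\nu_\fp(h)=\max(\lVert\Lambda^gh\rVert,\lVert\Lambda^gh'\rVert)$ if $\fp\mid\fn$.
This function takes values in $\{1,q,q^2,\dots\}$ and equals $1$ exactly on $K_{g,\fp}$.
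Since $L$ is balanced, the normalized local matrix coefficient of $\varphi_g$ is at most $\nu_\fp^{-m/8}$ in absolute value.

A coset $hK_{g,\fp}$ is determined by the images of at most two standard lattices in $F_\fp^{2g}$.
If $\nu_\fp(h)=q^j$, each image lies between $\varpi^j$ and $\varpi^{-j}$ times the original lattice.
So there are at most $q^{Cj}$ such cosets, with $C$ absolute.
The normalized integral over all of $G_g(\A_f)$ is therefore at most
$\prod_\fp\bigl(1+\sum_{j\ge1}(N\fp)^{(C-m/8)j}\bigr)$.
This tends to $1$ as $m\to\infty$, and $K_g$ contributes $1$.
\end{proof}

Write $[G]=G(F)\backslash G(\A)$.
For $\Phi\in\mathcal S(V(\A)^g)$ and a cusp form $f$ on $[G_g]$, put
$$
\theta(f,\Phi)(s)=\int_{[G_g]}\sum_{x\in V^g}(\omega(h)\Phi)(s^{-1}x)\,\overline{f(h)}\,\dd h .
$$

\begin{proposition}\label{prop:rallis}
There is a constant $c_0>0$ depending only on the measures such that, with $R$ denoting right translation,
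$$
\int_{[\Spin(V)]}|\theta(f,\Phi)(s)|^2\,\dd s
=c_0\int_{G_g(\A)}\langle\omega(h)\Phi,\Phi\rangle\,\overline{\langle R(h)f,f\rangle}\,\dd h .
$$
\end{proposition}

\begin{proof}
With $\mathrm O(V)$ in place of $\Spin(V)$, this is the Rallis inner product formula in the convergent range $m>4g+2$; see \cite{Ral84,Li92}.
To pass to the spin group we use a character argument that goes back to Kneser \cite{Kne61}; compare \cite[Proposition 6.1]{Yao26} for unitary groups.

For $\Psi\in\mathcal S(V(\A)^{2g})$, put $\theta_\Psi(s)=\sum_{x\in V^{2g}}\Psi(s^{-1}x)$.
The function $s_0\mapsto\int_{[\Spin(V)]}\theta_\Psi(ss_0)\,\dd s$ descends to the quotient of $[\mathrm O(V)]$ by $\Spin(V)(\A)$, which is a compact abelian group.
It suffices to show that this function is constant.
Equivalently, we must show that $\int_{[\mathrm O(V)]}\theta_\Psi\,\eta=0$ for every nontrivial character $\eta$ of that group.

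Let $\mathrm O_x$ be the stabilizer of $x\in V^{2g}$.
It is the orthogonal group of a nondegenerate subspace of codimension at most $4$.
It surjects onto $\mathrm O(V)(F_v)/\Spin(V)(F_v)$ for $v\ne v_1$, and for $v=v_1$ it does so modulo $-1$.
Since $-1\in\mathrm O(V)(F)$, the character $\eta$ is nontrivial on $\mathrm O_x(\A)$.
After unfolding, the orbit of $x$ contributes a multiple of $\int_{[\mathrm O_x]}\eta=0$.
\end{proof}

\section{Theta series in cohomology}\label{sec:theta}

\subsection{The theta forms}
In signature $(n,1)$, the forms of \cite{KM90,FM06} have a simple description, and we verify directly the properties that we use.
For a positive definite real $g\times g$ matrix $Y$, consider the Gaussian form of total mass one
$$
u_Y=\det(2Y)^{1/2}e^{-2\pi\,{}^t\xi Y\xi}\,\dd\xi_1\wedge\dots\wedge\dd\xi_g
$$
on $\R^g$.
For $x\in V^g$, put $\xi_x=(\xi_{x_1},\dots,\xi_{x_g}):\mathbf H^n\to\R^g$ and $T(x)=\frac12((x_i,x_j))_{i,j}$.
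For a $\Gamma$-invariant $\varphi\in\mathcal S(V(\A_f)^g)$, define
$$
\Theta_g(\tau;\varphi)=\sum_{x\in V^g}\varphi(x)\,e(T(x)\tau)\,(x_1\wedge\dots\wedge x_g)\otimes\xi_x^*u_{Y_{v_1}},
\qquad\Theta_g(\tau)=\Theta_g(\tau;\varphi_g).
$$
The terms decay like a Gaussian for the majorant of $z$, which at $v_1$ is $(x,x)+2\xi_x(z)^2$.
Hence $\Theta_g(\tau;\varphi)$ is a closed $\Gamma$-invariant $g$-form with values in $\Lambda^gE_\C$.
By definition,
\begin{equation}\label{eq:product}
\Theta_1(\tau)\wedge\Theta_1(\tau')=\Theta_2\begin{pmatrix}\tau&0\\0&\tau'\end{pmatrix}.
\end{equation}

The form $u_Y$ is the pullback of $u_1$ by the linear map $Y^{1/2}$.
By Cartan's formula, each derivative of $u_Y$ in $Y$ has a primitive that is a polynomial times a Gaussian.
Summing these primitives shows that the antiholomorphic derivatives of $\Theta_g(\tau;\varphi)$ are exact.
Thus the class $[\Theta_g(\tau;\varphi)]$ is holomorphic in $\tau$.

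\begin{proposition}\label{prop:span}
One has $[\Theta_1]\in S_1\otimes H^1(\Gamma,E_\C)$, and the values $[\Theta_1(\tau)]$ span $H^1(\Gamma,E_\C)$.
\end{proposition}

\begin{proof}
Write $x=x^+-\xi_xz$ with $x^+\in z^\perp$, and identify $z^\perp$ with the tangent and cotangent spaces at $z$.
Then $\dd\xi_x=x^+$, and $\dd z$ is the identity tensor.
With $y=Y_{v_1}$, we have
$$
e^{-2\pi y\xi_x^2}\,x\otimes\dd\xi_x
=e^{-2\pi y\xi_x^2}\Bigl(x^+\otimes x^+-\frac{\dd z}{4\pi y}\Bigr)+\frac1{4\pi y}\,\dd\bigl(e^{-2\pi y\xi_x^2}z\bigr).
$$
The last term contributes an exact form.
The components of the expression in parentheses are Hermite polynomials of degree two in $x^+$, so the first term contributes a theta series of weight $(n-1)/2+2=k+1$ at $v_1$.
The theta transformation law therefore gives
\begin{equation}\label{eq:modular}
[\Theta_1(\,\cdot\,;\varphi)]\big|_\kappa\gamma=[\Theta_1(\,\cdot\,;\omega(\gamma_f)^{-1}\varphi)],\qquad\gamma\in\SL_2(F).
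\end{equation}
These series have no constant term because $V$ is anisotropic.
By the Koecher principle, $[\Theta_1]$ is a cusp form.

Let $H$ be the span of its values.
The characteristic function of the completion of a chain lattice $M$ is obtained from $\varphi_1$ by local dilations and Fourier transforms, so it is a multiple of $\omega(h)\varphi_1$ for some $h\in\SL_2(\A_f)=\SL_2(F)K_1$.
By \eqref{eq:modular}, the Fourier coefficients of $[\Theta_1(\tau;\mathbf 1_{\widehat M})]$ lie in $H$.
Consequently, for every totally positive $t$, the sum of $c_1(x')$ over the $\Gamma$-orbits in $\{x'\in M:Q(x')=t\}$ lies in $H$.

Now let $Q(x)=t$.
By Lemma \ref{lem:orbits}, the orbit $\Gamma x$ consists of the vectors of $M(x)$ of norm $t$ that do not lie in the next smaller member of the chain at any prime.
This condition is automatic at the primes $\fp\nmid\fn$ where $t$ is a unit and $M(x)_\fp=L_\fp$.
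M\"obius inversion over the finitely many remaining primes gives $c_1(x)\in H$.
Theorem \ref{thm:BMM} completes the proof.
\end{proof}

\subsection{Injectivity of the lift}
We state the injectivity in dual form.

\begin{proposition}\label{prop:lift}
Let $g\in\{1,2\}$, and let $m$ be sufficiently large in terms of $F$.
Every element of $S_g$ equals $\lambda([\Theta_g(\tau)])$ for some linear functional $\lambda$ on $H^g(\Gamma,\Lambda^gE_\C)$.
\end{proposition}

\begin{proof}
At $z\in\mathbf H^n$, the form $\Theta_g$ takes values in the complexification of $\Lambda^gE\otimes\Lambda^gz^\perp$, which we equip with the metric given by the majorant.
Let $\mathcal C_z\subset\Lambda^gz^\perp\otimes\Lambda^gz^\perp$ be the Cartan component under $\SO(n)$.
It consists of the traceless symmetric tensors if $g=1$ and of the Weyl tensors if $g=2$.
Let $\Theta_g^{\mathcal C}$ be the orthogonal projection of $\Theta_g$ to this subbundle.

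Up to a constant, $\Theta_g^{\mathcal C}$ is the theta series of the Schwartz function $\Phi=\Phi_\infty\otimes\varphi_g$, where $\Phi_\infty$ is the Gaussian times the projection $p(x)$ of $(x_1^+\wedge\dots\wedge x_g^+)^{\otimes2}$ to $\mathcal C_z$.
The components of $p$ span the same space as the polynomials $\det((x_i,a_j))^2$, where $a_1,\dots,a_g$ span an isotropic subspace of $z^\perp\otimes\C$.
These polynomials are pluriharmonic of type $\det^2$, and they vanish on linearly dependent tuples.
Hence $\Theta_g^{\mathcal C}$ transforms with weight $\kappa$ and character $\chi$, and only nondegenerate indices occur in its Fourier expansion at any cusp.

For $f\in S_g$, put
$$
\eta_f=\int_{\Delta_g\backslash\HH_g}\Theta_g^{\mathcal C}(\tau)\,\overline{f(\tau)}\,(\det Y)^\kappa\,\dd\mu(\tau).
$$
We claim that $\eta_f$ is harmonic.
In the Weil representation at $v_1$, the two Casimir elements satisfy a relation $\omega(\Omega_{\mathrm O})=a\,\omega(\Omega_{\Symp})+b$.
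This is an identity in the complexified Weyl algebra, so $a$ and $b$ do not depend on the signature.
In signature $(m,0)$, the components of $x_1\wedge\dots\wedge x_g$ times the Gaussian are lowest weight vectors of weight $k+1$, and they span a copy of $\Lambda^g\C^m$.
Therefore $a\,\Omega_{\Symp}+b$ acts on $f$ by the eigenvalue of $\Omega_{\mathrm O}$ on $\Lambda^gE$.
It follows that $\Omega_{\mathrm O}$ acts on $\eta_f$ by the same scalar, and Kuga's lemma \cite[II.2]{BW00} proves the claim.

Next we show that $\eta_f\ne0$ if $f\ne0$.
At $v_1$, each component of $\Phi$ is the tensor product of a lowest weight vector of weight $n/2+2$ with the conjugate of one of weight $1/2$.
Its normalized matrix coefficient is $J^{-n/2-2}\,\overline J^{\,-1/2}=J^{-k-1}|J|^{-1}$.
At the other real places the coefficient is $J^{-k}$.
Viewing $f$ as a function on $[G_g]$, we also have $\langle R(h)f,f\rangle=\prod_{v\mid\infty}J(h_v)^{-\kappa_v}\langle R(h_f)f,f\rangle$.
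So the archimedean integrand in Proposition \ref{prop:rallis} is positive.
By strong approximation for $\Spin(V)$, the number $\lVert\eta_f\rVert^2$ is a positive multiple of
$$
\int_{G_g(\A_f)}\langle\omega(h)\varphi_g,\varphi_g\rangle\,\overline{\langle R(h)f,f\rangle}\,\dd h .
$$
The subgroup $K_g$ contributes $\lVert\varphi_g\rVert^2\lVert f\rVert^2$.
By Lemma \ref{lem:finite}, its complement contributes at most half as much in absolute value.
Thus $\eta_f\ne0$.

Finally, put $f^\sharp(\tau)=\langle\Theta_g(\tau),\eta_f\rangle=\langle\Theta_g^{\mathcal C}(\tau),\eta_f\rangle$, using the $L^2$ inner product on $\Gamma\backslash\mathbf H^n$.
Since $\eta_f$ is harmonic, the first expression is a linear functional of $[\Theta_g(\tau)]$, so $f^\sharp$ is holomorphic.
The second expression then shows that $f^\sharp\in S_g$.
We have $\langle f^\sharp,f\rangle=\lVert\eta_f\rVert^2$, so the linear endomorphism $f\mapsto f^\sharp$ of $S_g$ is injective, and hence surjective.
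\end{proof}

\section{Restriction to the diagonal}\label{sec:restriction}

In this section $\kappa$ and $\chi$ are as in Theorem \ref{thm:witt}, and $k$ is large.
The letter $C$ denotes positive constants depending only on $F$ and $\fn$, and $N$ denotes the product over the real places.
For $Z=h\cdot i$ and $Z'=h'\cdot i$ in $\HH_g$, put
$$
\nu(Z,Z')=\prod_v|J(h_v^{-1}h'_v)|\ge1 .
$$
By \eqref{eq:J}, we have $\nu(Z,Z'')\le C\nu(Z,Z')\nu(Z',Z'')$.
Since $|J|^{-5}$ is integrable, it follows that
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Delta_g}\nu(Z,\gamma Z')^{-5}\le C\,\nu(Z,i)^5\,\nu(Z',i)^5 .
\end{equation}

\subsection{Fourier coefficients in large weight}
Let $\ell=g_\ell\infty$, with $g_\ell\in\SL_2(F)$, run over representatives of the cusps of $\Delta_1$.
Let $P_\ell$ be the stabilizer of $\infty$ in $g_\ell^{-1}\Delta_1g_\ell$, and let $N_\ell\subset P_\ell$ be its subgroup of translations.
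The group $P_\ell$ acts on $y=\operatorname{Im}\tau$ through a subgroup $U_\ell$ of finite index in the group of squares of units.

For $f\in S_1$, write $f|_\kappa g_\ell=\sum_ta_\ell(t)e(t\tau)$, where $t$ runs over the totally positive elements of a lattice in $F$.
Choose a set $\mathcal T_\ell$ of representatives of these indices modulo $U_\ell$ such that
\begin{equation}\label{eq:reduced}
C^{-1}N(t)^{1/d}\le t_v\le C\,N(t)^{1/d}\quad\text{for all }v.
\end{equation}
Note that $N(t)\ge C^{-1}$.
Define the mass of a Fourier term by
$$
w_\ell(t)=\int_{N_\ell\backslash\HH_1}|a_\ell(t)e(t\tau)|^2y^\kappa\,\dd\mu .
$$
Fix a fundamental domain $\mathcal F$ for $\Delta_1$ contained in the union of the translates of a Siegel set by the $g_\ell$.

\begin{lemma}\label{lem:fourier}
For $f\in S_1$ and $t\in\mathcal T_\ell$, one has
$$
w_\ell(t)\le C\,N(t)\lVert f\rVert^2
\qquad\text{and}\qquad
\int_{\mathcal F}|f|_\kappa^2\,\nu(\tau,i)^{10}\,\dd\mu\le Ck^{5d}\lVert f\rVert^2 .
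$$
\end{lemma}

\begin{proof}
For the probability measure proportional to $|e(t\tau)|^2y^\kappa\dd\mu$, the variables $4\pi t_vy_v$ are independent and have gamma distributions of shape $\kappa_v-1$.
So at least half of the mass lies in the set $\Omega\subset N_\ell\backslash\HH_1$ defined by $\kappa_v/2\le4\pi t_vy_v\le2\kappa_v$.
Bessel's inequality gives $w_\ell(t)\le2\int_\Omega\bigl|f|_\kappa g_\ell\bigr|_\kappa^2\,\dd\mu$.

Suppose that $\tau$ and $\gamma\tau$ both lie over $\Omega$, where $\gamma\in g_\ell^{-1}\Delta_1g_\ell$ has lower row $(c,c')$.
Then $|c_v\tau_v+c'_v|\le2$ for all $v$.
Hence $|c_v|\le2/y_v\le C\,N(t)^{1/d}$, and $c'$ has at most $C$ possible values for each $c$.
The lower row lies in a fixed lattice and determines $N_\ell\gamma$.
Thus the fibers of $\Omega\to\Delta_1\backslash\HH_1$ have at most $C\,N(t)$ points, which proves the first bound.

On the Siegel set we have $\nu(g_\ell\tau,i)^2\le C\,N(y)$.
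By Parseval's identity and the formula for the fifth moment of a gamma distribution, the second integral is at most
$$
C\sum_\ell\int_{P_\ell\backslash\HH_1}\bigl|f|_\kappa g_\ell\bigr|_\kappa^2\,N(y)^5\,\dd\mu
\le Ck^{5d}\sum_\ell\sum_{t\in\mathcal T_\ell}\frac{w_\ell(t)}{N(t)^5}.
$$
The second bound now follows from the first.
\end{proof}

Inequalities between positive semidefinite Hermitian forms are preserved by tensor products.
For $f\in S_1\otimes S_1$, define the mass $w_{\ell,\ell'}(t,t')$ of a Fourier term at a pair of cusps in the same way as above.
Lemma \ref{lem:fourier} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:tensor}
w_{\ell,\ell'}(t,t')\le C\,N(tt')\lVert f\rVert^2,
\qquad
\int_{\mathcal F\times\mathcal F}|f|_\kappa\,\nu(Z,i)^5\,\dd\mu(Z)\le Ck^{5d}\lVert f\rVert .
\end{equation}

\subsection{Extension by Poincar\'e series}
On $\HH_g$, consider the kernel
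$$
B(Z,Z')=\prod_v\det\Bigl(\frac{Z_v-\overline{Z'_v}}{2i}\Bigr)^{-\kappa_v}.
$$
Its pointwise Petersson norm in the two variables is at most $\nu(Z,Z')^{-k}$.
By Godement's theorem \cite{God58}, the series $\sum_{\gamma\in\Delta_g}\chi(\gamma)B(\,\cdot\,,Z')|_\kappa\gamma$ is a positive multiple of the reproducing kernel of $S_g$.
For $g=1$, the reproducing kernel is this series times $c_\kappa/2$, where $c_\kappa=\prod_v(\kappa_v-1)/4\pi$.

\begin{lemma}\label{lem:dimension}
One has $\dim S_1\ge C^{-1}k^d$.
\end{lemma}

\begin{proof}
Fix a compact subset of $\mathcal F$ of positive measure whose points have stabilizer $\{\pm1\}$.
On this set, $\sum_{\gamma\ne\pm1}\nu(\tau,\gamma\tau)^{-k}$ tends to zero uniformly as $k\to\infty$.
So the Petersson norm of the reproducing kernel on the diagonal is $c_\kappa(1+o(1))$ there.
Its integral over $\mathcal F$ is $\dim S_1$.
\end{proof}

Put $\mathcal D=\HH_1\times\HH_1\subset\HH_2$, with the product measure.
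For $\gamma\in\Symp_4(F)$ and a holomorphic function $f$ on $\mathcal D$ with $|f|_\kappa$ bounded, define
\begin{equation}\label{eq:A}
(A_\gamma f)(Z)=c_\kappa^2\int_{\mathcal D}\bigl(B(\,\cdot\,,Z')|_\kappa\gamma^{-1}\bigr)(Z)\,f(Z')\,(\det Y')^\kappa\,\dd\mu(Z'),\qquad Z\in\mathcal D.
\end{equation}
The Bergman formula in genus one says that $A_1f=f$.
If $h,h'\in\Symp_4(F)$ preserve $\mathcal D$, then $A_{h\gamma h'}=\pi(h)A_\gamma\pi(h')$, where $\pi(h)f=f|_\kappa h^{-1}$.

For $f\in\Sym^2S_1$, set
$$
\mathcal Rf=\sum_{\gamma\in\Delta_2/(\Delta_1\times\Delta_1)}\chi(\gamma)A_\gamma f .
$$
By unfolding, $\mathcal Rf$ is a multiple of the integral of $f$ over $\mathcal F\times\mathcal F$ against the reproducing kernel of $S_2$.
In particular, it is the restriction of an element of $S_2$.
By \eqref{eq:sum} and \eqref{eq:tensor}, the sum and integrals in $\langle\mathcal Rf,f\rangle$ converge absolutely.

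To sort the cosets, view $\Symp_4$ as the group of an orthogonal sum of two symplectic planes, and write $\gamma=(\gamma_{ij})$ in $2\times2$ blocks accordingly.
Then $\gamma^{-1}=(\gamma_{ji}^*)$, where $X^*$ is the adjugate of $X$.
Hence
$$
\alpha(\gamma):=\det\gamma_{11}=\det\gamma_{22}=1-\det\gamma_{12}=1-\det\gamma_{21}.
$$
The function $\alpha$ is invariant under $\SL_2\times\SL_2$ on both sides.
The group $\Delta_2$ consists of the elements whose blocks lie in the order $\mathcal E\subset M_2(\OO)$ of matrices that are upper triangular modulo $\fn$.
It follows that the cosets with $\alpha=1$ are represented, without repetition, by
$$
\mathbf n(X)=\begin{pmatrix}1&X\\-X^*&1\end{pmatrix},\qquad X\in\mathcal E,\quad\det X=0 .
$$
The cosets with $\alpha=0$ are represented by the elements $\mathbf n(X)s$, where $s$ exchanges the two planes.
Since $\chi(\mathbf n(X))=1$ and $\chi(s)\pi(s)f=f$, we obtain
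\begin{equation}\label{eq:decomposition}
\mathcal Rf=2f+2\,\mathcal R_1f+\mathcal R_2f,
\qquad
\mathcal R_1f=\sum_{\substack{0\ne X\in\mathcal E\\ \det X=0}}A_{\mathbf n(X)}f,
\end{equation}
where $\mathcal R_2$ collects the cosets with $\alpha\notin\{0,1\}$.

\begin{lemma}\label{lem:hyperbolic}
There is an absolute constant $\varepsilon>0$ such that $|\langle\mathcal R_2f,f\rangle|\le Ck^{12d}(1+\varepsilon)^{-k}\lVert f\rVert^2$.
\end{lemma}

\begin{proof}
On the maximal compact subgroup $\mathrm U(2)\subset\Symp_4(\R)$, the determinants of the blocks have absolute value at most $1$, so $0\le\alpha\le1$.
Since $|J|$ is proper and exceeds $1$ outside $\mathrm U(2)$, there is $\varepsilon>0$ such that $|J|\ge1+\varepsilon$ wherever $|\alpha(1-\alpha)|\ge1$.

If $\gamma\in\Delta_2$ and $\alpha(\gamma)\notin\{0,1\}$, the nonzero algebraic integer $\alpha(\gamma)(1-\alpha(\gamma))$ has a conjugate of absolute value at least $1$.
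By the invariance of $\alpha$, we get $\nu(Z,\gamma Z')\ge1+\varepsilon$ for all $Z,Z'\in\mathcal D$.
Thus $\nu(Z,\gamma Z')^{-k}\le(1+\varepsilon)^{5-k}\nu(Z,\gamma Z')^{-5}$.
The assertion follows from \eqref{eq:sum}, \eqref{eq:tensor}, and $c_\kappa\le k^d$.
\end{proof}

\subsection{The unipotent terms}
For $a\ge1$, consider the normalized Bessel function
$$
j_a(x)=\frac{\int_{-1}^1(1-s^2)^{a-1/2}\cos(xs)\,\dd s}{\int_{-1}^1(1-s^2)^{a-1/2}\,\dd s}
=\Gamma(a+1)\Bigl(\frac2x\Bigr)^aJ_a(x).
$$
Clearly $|j_a|\le1$.
The Bessel function $J_a$ is bounded by $1$ on the positive real axis, and its first positive zero exceeds $a$ \cite[\S\S13.42, 15.3]{Wat44}.
For integral $a$, the inequality $a!\le e\,a^{a+1/2}e^{-a}$ therefore gives
\begin{equation}\label{eq:bessel}
j_a(x)>0\quad(0\le x\le a),
\qquad
|j_a(x)|\le e\sqrt a\,\Bigl(\frac{2a}{ex}\Bigr)^a\quad(x\ge a).
\end{equation}

\begin{lemma}\label{lem:unipotent}
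The number $\langle\mathcal R_1f,f\rangle$ is real, and $\langle\mathcal R_1f,f\rangle\ge-Ck^{8d}(2/e)^k\lVert f\rVert^2$.
\end{lemma}

\begin{proof}
For $X=\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)$, the element $\mathbf n(X)$ acts on $\HH_2$ as translation by $\left(\begin{smallmatrix}0&b\\b&0\end{smallmatrix}\right)$.
Denote the corresponding operator \eqref{eq:A} by $A^b$.
At each real place, Siegel's gamma integral expresses the factor of $B(Z,Z')$ as a constant times
$$
\int_{T>0}(\det T)^{\kappa_v-3/2}\exp\bigl(2\pi i\operatorname{tr}T(Z_v-\overline{Z'_v})\bigr)\,\dd T,
\qquad T=\begin{pmatrix}t&r\\r&t'\end{pmatrix}.
$$
For diagonal $Z$ and $Z'$, translation by $b$ inserts the factor $e^{-4\pi irb_v}$ in the integral over $r^2<tt'$.
Comparing with $A^0=\operatorname{id}$ and applying Fourier inversion in the real parts, we see that $A^b$ multiplies $e(t\tau)e(t'\tau')$ by
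$$
\beta(b,t,t')=\prod_vj_{\kappa_v-1}(x_v),\qquad x_v=4\pi|b_v|\sqrt{t_vt'_v}.
$$
The operator $A^b$ commutes with translations, so it acts in this way on each Fourier coefficient of a cusp form.

Conjugation by $(h,h')\in\SL_2\times\SL_2$ takes $\mathbf n(X)$ to $\mathbf n(hXh'^{-1})$.
Group the matrices $X$ in \eqref{eq:decomposition} by their image and kernel, which form a pair of cusps.
Those belonging to $(\ell,\ell')$ are the matrices $g_\ell\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)g_{\ell'}^{-1}$, where $b\ne0$ runs over a fractional ideal $\mathfrak b_{\ell,\ell'}$.
Unfolding the inner product to $P_\ell\backslash\HH_1\times P_{\ell'}\backslash\HH_1$ and using Parseval's identity, we find
\begin{equation}\label{eq:unfolded}
\langle\mathcal R_1f,f\rangle=\sum_{\ell,\ell'}\ \sum_{t\in\mathcal T_\ell,\ t'\in\mathcal T_{\ell'}}w_{\ell,\ell'}(t,t')\sum_{0\ne b\in\mathfrak b_{\ell,\ell'}}\beta(b,t,t').
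\end{equation}
The estimates below also show that this series converges absolutely.

Put $\rho=\max_vx_v/(\kappa_v-1)$, and let $R\ge1$.
Since $|N(b)|\ge C^{-1}$, the inequality $\rho\le R$ implies $N(tt')\le C(kR)^{2d}$.
By \eqref{eq:reduced}, it also implies $|b_v|\le CkR$ for all $v$.
Hence at most $C(kR)^{5d}$ triples $(b,t,t')$ satisfy $\rho\le R$.
By \eqref{eq:tensor}, their weights $w_{\ell,\ell'}(t,t')$ sum to at most $C(kR)^{7d}\lVert f\rVert^2$.

By \eqref{eq:bessel}, the terms of \eqref{eq:unfolded} with $\rho\le1$ are nonnegative.
For $\rho>1$ we have $|\beta|\le e\sqrt k\,(2/(e\rho))^{k-1}$.
Summing over the ranges $2^i<\rho\le2^{i+1}$, these terms contribute at most
$$
C\sqrt k\,(2/e)^k\lVert f\rVert^2\sum_{i\ge0}(2^ik)^{7d}\,2^{-i(k-1)}\le Ck^{8d}(2/e)^k\lVert f\rVert^2
$$
in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:witt}]
For large $k$, equation \eqref{eq:decomposition} and Lemmas \ref{lem:hyperbolic} and \ref{lem:unipotent} give $\operatorname{Re}\langle\mathcal Rf,f\rangle\ge\lVert f\rVert^2$.
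So $\mathcal R$ is an injective endomorphism of the finite-dimensional space $\Sym^2S_1$, and is therefore surjective.
Its image consists of restrictions of elements of $S_2$.
\end{proof}

\section{Cup products and local rigidity}\label{sec:rigidity}

\subsection{Injectivity of the cup product}

\begin{proof}[Proof of Theorem \ref{thm:cup}]
Consider the map $H^1(\Gamma,E_\C)^*\to S_1$ given by $\lambda\mapsto\lambda([\Theta_1])$.
It is injective by Proposition \ref{prop:span} and surjective by Proposition \ref{prop:lift}.
Thus $\dim H^1(\Gamma,E)=\dim S_1$, and part (i) follows from Lemma \ref{lem:dimension}.

We may now write $[\Theta_1(\tau)]=\sum_if_i(\tau)\,b_i$, where $(f_i)$ is a basis of $S_1$ and $(b_i)$ is a basis of $H^1(\Gamma,E_\C)$.
The cup product with values in $\Lambda^2E$ is symmetric, and \eqref{eq:product} gives
$$
[\Theta_2(\operatorname{diag}(\tau,\tau'))]=\sum_{i,j}f_i(\tau)f_j(\tau')\,b_i\cup b_j .
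$$
Let $(a_{ij})$ be any symmetric matrix.
By Theorem \ref{thm:witt}, the tensor $\sum a_{ij}f_i\otimes f_j$ is the restriction of an element of $S_2$.
By Proposition \ref{prop:lift}, that element equals $\lambda([\Theta_2])$ for a functional $\lambda$ on $H^2(\Gamma,\Lambda^2E_\C)$.
Comparing coefficients gives $\lambda(b_i\cup b_j)=a_{ij}$.
Hence the classes $b_i\cup b_j$ with $i\le j$ are linearly independent, which proves part (ii).
\end{proof}

\subsection{Local rigidity}
We recall the standard second order criterion.

\begin{lemma}\label{lem:criterion}
Let $\rho:\Gamma\to G$ be a homomorphism from a finitely presented group to a linear Lie group with Lie algebra $\mathfrak g$.
If $[u,u]\ne0$ in $H^2(\Gamma,\mathfrak g)$ for every nonzero $u\in H^1(\Gamma,\mathfrak g)$, then $\rho$ is locally rigid.
\end{lemma}

\begin{proof}
Choose a presentation with $a$ generators and $b$ relations.
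In exponential coordinates centered at $\rho$, the homomorphisms are the zeros of an analytic germ $\Psi:\mathfrak g^a\to\mathfrak g^b$.
Write $\Psi=\Psi_1+\Psi_2+\cdots$ in homogeneous terms, so that $\ker\Psi_1$ is the space of cocycles.
Let $W\subset\mathfrak g^a$ be a complement to the coboundaries.
By the implicit function theorem, every homomorphism near $\rho$ is conjugate to one whose coordinate is a small element of $W$.

If $\rho$ is not locally rigid, there are therefore unit vectors $u_i\in W$ and positive numbers $\varepsilon_i\to0$ with $\Psi(\varepsilon_iu_i)=0$.
Passing to a subsequence, we may assume that $u_i\to u$.
Dividing by $\varepsilon_i$ gives $\Psi_1(u)=0$, so $u$ is a cocycle with nonzero class.
Projecting to the cokernel of $\Psi_1$ and dividing by $\varepsilon_i^2$ gives $\Psi_2(u)\in\operatorname{im}\Psi_1$.
Thus $u$ extends to a deformation of second order.
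This forces $[u,u]=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Calabi--Weil rigidity, $H^1(\Gamma,\Lambda^2E)=0$; see \cite[VII.6]{BW00}.
Since $\mathfrak{sl}_{n+1}(\R)=\Lambda^2E\oplus E_2$, Corollary \ref{cor:vanishing} shows that $\Gamma$ is infinitesimally rigid, and hence locally rigid, in $\SL_{n+1}(\R)$.

Now let $G$ be $\SO(n+r,1)$ or $\SO(n,1+r)$.
Then $\mathfrak g=\Lambda^2E\oplus(E\otimes\R^r)\oplus\Lambda^2\R^r$.
Using Corollary \ref{cor:vanishing} again, every class in $H^1(\Gamma,\mathfrak g)$ has the form $u=\sum_iu_i\otimes e_i$, where $u_i\in H^1(\Gamma,E)$ and $(e_i)$ is an orthonormal basis of $\R^r$.
The component of $[u,u]$ in $H^2(\Gamma,\Lambda^2E)$ is a nonzero multiple of $\sum_iu_i\cup u_i$.
If $u\ne0$, then $\sum_iu_i^2\ne0$ in $\Sym^2H^1(\Gamma,E)$, because the $u_i$ are real.
Theorem \ref{thm:cup} gives $[u,u]\ne0$, and Lemma \ref{lem:criterion} applies.

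For $r=1$ the argument also works for complex classes, so $\Gamma$ is locally rigid in $\SO_{n+2}(\C)$.
Near the inclusion, the complex points of the representation scheme thus form a single orbit, which is smooth.
The Zariski tangent space of the scheme exceeds that of the orbit by $H^1(\Gamma,E_\C)\ne0$, so the scheme is nonreduced.
The last assertion follows from the examples below.
\end{proof}

\subsection{Examples over $\Q(\sqrt5)$}\label{subsec:examples}
Let $F=\Q(\sqrt5)$, which has narrow class number one, and let $v_1$ be the place with $\sqrt5>0$.
Let $P$ be the lattice $\OO^2$ with the quadratic form
$$
x^2+xy+\tfrac{1-\sqrt5}{2}\,y^2 .
$$
Its discriminant $2\sqrt5-1$ has norm $-19$.
Hence $P$ has signature $(1,1)$ at $v_1$, is positive definite at the other real place, and is unimodular away from one prime above $19$.
Let $\mathsf A_2$ and $\mathsf E_8$ denote the root lattices tensored with $\OO$, normalized so that roots have $Q=1$.

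Every large even integer can be written as $m=2+2j+8(a+b)$ with $0\le j\le3$ and $|a-b|\le1$.
Set
$$
L=P\perp\mathsf A_2^{\,j}\perp\mathsf E_8^{\,a}\perp\mathsf E_8(57)^{b}.
$$
The ideal $\fn=57\OO$ is squarefree and prime to $2$, and $L$ is unimodular away from $\fn$.
At a prime dividing $\fn$, its Jordan decomposition has the form $M_0\perp M_1(\varpi)$, where the ranks are at least $8a$ and $8b$, respectively.
Both exceed $m/4$ when $m$ is large.
Thus $L$ is balanced of level $57\OO$, and Theorems \ref{thm:cup} and \ref{thm:rigid} apply to $\Gamma_L$ for every sufficiently large odd $n=m-1$.

\end{document}
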